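\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Braiding codimension-two submanifolds in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed, oriented, smooth $n$--manifold in $S^{n+2}$ can be isotoped to a simple closed braid; that is, after isotopy, it lies in a tubular neighborhood of the standard $S^n$ and projects to $S^n$ as a branched covering with only simple branch points. This generalizes Alexander's theorem to all dimensions, and the case $n=3$ answers a question of Etnyre and Furukawa. The braid can be taken to be the zero set of a monic polynomial whose coefficients are polynomial functions on $S^n$. We also prove the piecewise linear version, in every dimension and every codimension greater than one. The method resembles bridge trisections: we cut the submanifold into trivial disks, each with a bridge ball in a page of the standard open book. We conclude with a conjectural analogue of Markov's theorem.
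\end{abstract}

\maketitle

\section{Introduction}

Alexander showed that every oriented link in $S^3$ is isotopic to a closed braid~\cite{Al1}. One proof cuts a diagram into overpasses and underpasses. Each such arc is a bridge, parallel to the boundary of the half-space above or below the diagram, and so an arc that runs the wrong way around the axis can be swung across it.

The statement makes sense in every dimension. The complement of an unknotted circle in $S^{n+2}$ is $S^n\times\C$, and an oriented $n$--manifold in $S^n\times \C$ is a \emph{closed braid} if its projection to $S^n$ is an orientation-preserving branched covering. For $n=2$, Alexander's theorem was announced by Viro and proved by Kamada~\cite{Ka1,Ka2}, following Rudolph's work on ribbon surfaces~\cite{Ru}. For $n=3$, Hilden, Lozano, and Montesinos showed that every closed, oriented 3--manifold has \emph{some} braided embedding in $S^5$~\cite{HLM}. Etnyre and Furukawa used braided embeddings to construct contact embeddings, and they asked whether \emph{every} smooth embedding in $S^5$ can be braided~\cite{EF}. Kolay proved the piecewise linear (PL) version for $n=3$~\cite{Ko}. As far as we know, the smooth problem has been open for all $n\geq3$, and the PL problem for all $n\geq 4$. Our first result settles the smooth problem. (Definitions are given in Section~\ref{sec:prelim}.)

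\begin{theorem}\label{main}
For every $n\geq1$, every closed, oriented, smooth $n$--dimensional submanifold of $S^{n+2}$ is smoothly isotopic to a simple closed braid.
\end{theorem}

Here \emph{simple} means that the only singularities of the projection are modeled on $(y,\zeta)\mapsto(y,\zeta^2)$, where $y\in \R^{n-2}$ and $\zeta\in\C$. The branch set in $S^n$ is then an immersed submanifold. When $n=3$ it can be made embedded, as in the definition of~\cite{EF}.

\begin{corollary}\label{cor3}
Every closed, oriented 3--manifold smoothly embedded in $S^5$ is isotopic to a closed braid whose projection is a simple covering of $S^3$ branched over a link.
\end{corollary}

The braids that we construct are polynomial coverings, in the spirit of Hansen~\cite{Ha}. This gives an algebraic normal form, which for classical links is due to Bode and Dennis~\cite{BD}.

\begin{corollary}\label{corpoly}
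Every closed, oriented, smooth $n$--dimensional submanifold of $S^{n+2}$ is isotopic to the zero set in $S^n\times\C$ of a function
\[ f(x,w)=w^d+a_1(x)w^{d-1}+\dots+a_d(x),\qquad a_j\in\C[x_0,\dots,x_n],\]
which has $0$ as a regular value and has no root in $w$ of multiplicity greater than two.
\end{corollary}

We can also say which 4--manifolds can be braided.

\begin{corollary}\label{cor4}
A closed, connected, oriented, smooth 4--manifold embeds in $S^6$ as a simple closed braid if and only if it is spin and has signature zero.
\end{corollary}

Our second theorem settles the PL problem. It needs no local flatness, and it holds in higher codimension as well, where Kolay obtained the result in a range of dimensions~\cite{Ko}.

\begin{theorem}\label{mainPL}
Let $n\geq 1$ and $k\geq2$. Every closed, oriented PL $n$--manifold in $\R^{n+k}$ is PL ambient isotopic to a closed braid.
\end{theorem}

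The obstacle to Alexander's argument is that a diagram in higher dimensions has triple points, at which the middle sheet is neither an overpass nor an underpass. We avoid it with a construction that resembles the bridge trisections of Meier and Zupan~\cite{MZ1,MZ2}. They flatten a knotted surface into level pieces using a Morse function, and then cut it into trivial disks, which can be repositioned freely relative to their boundaries. In $S^4$ the disks are not sorted into ``over'' and ``under.'' They are arranged around a central 2--sphere, along which three pages of the standard open book meet. Bridge positions have since been extended to higher dimensions~\cite{ABKNP,CMRZ}. Our disks are also arranged around a central sphere, and we let the number of pages be arbitrarily large. A small disk on a middle sheet always has a bridge ball in \emph{some} page, and pushing the disk across this ball reverses its sign. In the classical setting, many pages are used in a similar way in arc presentations~\cite{Cr}.

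This suffices for Theorem~\ref{mainPL}. The smooth case needs two further ingredients. First, we process the disks in the order of their pages, so that earlier moves do not obstruct later ones. Second, we join neighboring sheets by an explicit quadratic model, which creates only simple branch points.

Section~\ref{sec:prelim} introduces folded submanifolds, which are the intermediate stages of the isotopy. Section~\ref{sec:exs} contains examples, including the quadratic model. The theorems and corollaries are proved in Section~\ref{sec:proofs}, and in Section~\ref{sec:unique} we discuss uniqueness.

\section{Preliminaries}\label{sec:prelim}

Except in Subsection~\ref{subsec:PL}, we work in the smooth category. Manifolds may be disconnected, and isotopies are isotopies of oriented submanifolds. View $S^{n+2}$ as the unit sphere in $\R^{n+1}\times\C$. The \emph{axis} is the circle $A=S^{n+2}\cap(\{0\}\times\C)$. Dividing by the norm of the first coordinate identifies $S^{n+2}\setminus A$ with $S^n\times\C$. We write $(x,w)$ for a point of this product and $p(x,w)=x$ for the projection. The \emph{page} $\Pi_\theta$ is the closure in $S^{n+2}$ of $S^n\times[0,\infty)e^{i\theta}$. It is an $(n+1)$--ball that meets $A$ in one point. When $n=2$, any three pages form the spine of the genus zero trisection of $S^4$.

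\begin{definition}\label{def:braid}
Let $M\subset S^n\times\C$ be an oriented $n$--manifold. A point of $M$ is \emph{positive} or \emph{negative} if $p|_M$ is an orientation-preserving or orientation-reversing immersion there. It is a \emph{branch point} if nearby $M$ is given by an equation
\[(w-a(x))^2=\delta(x),\]
where $a$ and $\delta$ are smooth, $\delta$ is a submersion to $\C$ vanishing at the point, and the nearby points with $\delta\neq0$ are positive. A closed $M$ is a \emph{simple closed braid} if each of its points is positive or a branch point.
\end{definition}

Near a branch point, $\zeta=w-a(x)$ is a complex coordinate on $M$ transverse to the set of branch points, and $\delta\circ p=\zeta^2$. Thus a simple closed braid is a branched covering of $S^n$ with the local model stated in the introduction.

\begin{lemma}\label{lem:poly}
The simple closed braids are exactly the zero sets, oriented by $p$, of monic polynomials $f(x,w)$ in $w$ with smooth coefficients $S^n\to\C$ that satisfy the following condition.
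\begin{enumerate}
\item[$(*)$] Wherever $f=\pd_wf=0$, we have $\pd_w^2f\neq0$, and $d_xf:T_xS^n\to\C$ is onto.
\end{enumerate}
\end{lemma}

\begin{proof}
Over a small ball in $S^n$, a simple closed braid is a disjoint union of pieces given by equations $w-a=0$ or $(w-a)^2-\delta=0$. The product of these equations satisfies $(*)$. It is determined by its roots on a dense set, so the local products agree on overlaps. Conversely, a factorization of a monic polynomial into coprime monic factors varies smoothly with the coefficients, by the implicit function theorem. Hence a polynomial satisfying $(*)$ is locally a product of factors of these two types.
\end{proof}

During the isotopy we allow negative points, provided that they are separated from the positive ones by a crease.

\begin{definition}\label{def:folded}
A \emph{folded submanifold} is a union $M=P\cup N$ of compact, oriented $n$--manifolds in $S^n\times\C$ with the following properties.
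\begin{enumerate}
\item $P\cap N=\pd P=\pd N$, and $P$ and $N$ induce opposite orientations on this \emph{crease}.
\item Every point of $N$ is negative. Every point of $P$ is positive, apart from branch points in $\Int P$.
\item $P$ and $N$ are nowhere tangent along the crease.
\end{enumerate}
\end{definition}

Rounding the crease produces a closed, oriented submanifold that is unique up to isotopy, and we call folded submanifolds \emph{isotopic} if their roundings are. Near a point of the crease, $P$ and $N$ project to the same half-space $\{\sigma\geq0\}$ of $S^n$, and they are graphs
\[ N:\ w=a(x),\qquad\qquad P:\ w=a(x)+\sigma(x)\psi(x),\qquad \psi\neq0 .\]
We call $\arg\psi$ the \emph{crease angle} at this point. For $\pi/4\leq\theta<3\pi/4$, we say that $M$ is \emph{$\theta$--folded} if every crease angle has a representative in $(-5\pi/4,\theta)$. This interval has length less than $2\pi$, so the representative is unique and continuous.

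A translation $(x,w)\mapsto(x,w+a(x))$ changes $M$ by an isotopy and preserves all of these notions. An open subset $U\subset N$ is \emph{flat} if it lies in $S^n\times\{0\}$, in which case we regard it as a subset of $S^n$. A direction $\theta$ is \emph{clear} at $x\in S^n$ if $M$ misses the open ray $\{x\}\times(0,\infty)e^{i\theta}$. The fibers of $p|_M$ are finite, so all but finitely many directions are clear at any given point.

\begin{lemma}\label{lem:open}
Suppose that $M$ is $\theta$--folded, that $U\subset N$ is flat, and that $\theta$ is clear at $x\in U$. Then every direction near $\theta$ is clear at every point of $S^n$ near $x$.
\end{lemma}

\begin{proof}
Otherwise there are points $(x_j,r_je^{i\theta_j})\in M$ with $r_j>0$, $x_j\to x$, and $\theta_j\to\theta$. Since $M$ is compact and $\theta$ is clear at $x$, these points converge to $(x,0)$. Near $(x,0)$, the manifold $N$ lies in $\{w=0\}$. So the points eventually lie in $P$, and $x$ is a point of the crease with crease angle $\theta$. This is impossible for a $\theta$--folded submanifold.
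\end{proof}

Finally, we describe the disks into which $N$ will be cut. A \emph{cell} in a compact $n$--manifold $N$ is a compact $n$--dimensional submanifold with corners $H\subset N$ with two properties. Its boundary is the union of $H\cap\pd N$ and a properly embedded hypersurface, which meet along the corners, and it becomes a smooth $n$--ball when the corners are rounded. Either part of $\pd H$ may be empty. Let $N\ominus H\subset N$ be the closure of $N\setminus H$, with its corners rounded. A submanifold $N'\subset N$ \emph{approximates} $N\ominus H$ if there is a diffeomorphism $N\ominus H\to N'$ that is $C^0$--close to the inclusion.

\begin{lemma}\label{lem:carve}
Let $K\subset O\subset N$, with $K$ compact and $O$ open. There is a sequence $N=N_0\supset N_1\supset\dots\supset N_m$ such that $N_m\cap K=\emptyset$ and $N_j=N_{j-1}\ominus H_j$ for a cell $H_j\subset O$ of $N_{j-1}$. This remains true if at each step $N_j$ is replaced by a sufficiently close approximation, with the later cells chosen accordingly.
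\end{lemma}

\begin{proof}
Take a fine smooth triangulation of $N$, and let $L\subset O$ be the subcomplex formed by the simplices that meet $K$ and their faces. A thin regular neighborhood of $L$ is the union of one handle for each simplex of $L$, or a half-handle if the simplex lies in $\pd N$. Delete these in order of increasing dimension. Each is a cell in what remains. If $N_j$ is replaced by an approximation, carry the later cells along by the approximating diffeomorphism. There are finitely many steps, and the conditions $H_j\subset O$ and $N_m\cap K=\emptyset$ survive $C^0$--small changes.
\end{proof}

\section{Examples}\label{sec:exs}

\subsection{Braids of small degree}

The polynomial $f=w$ defines the unknot $S^n\times\{0\}$. If $g:S^n\to\C$ has $0$ as a regular value, then $f=w^2-g(x)$ satisfies $(*)$, and its zero set is a double cover of $S^n$ branched along $g^{-1}(0)$. For $n=3$, this braids the double branched cover of any link. The next example is a local version of this one, in which part of the zero set is discarded.

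\subsection{Cutting a zigzag}\label{subsec:model}

Fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $[-2,2]$ and vanishes outside $[-3,3]$. For $\lambda\in[0,1]$, set
\[ c=\tfrac12(1-s^2)-\lambda\chi(s),\]
and consider the equation
\begin{equation}\label{eq:quad}
w^2-(1-is)\,w+c=0 .
\end{equation}
Define a subset of $\R\times\C$ by
\[ z_\lambda=\{(s,0): c\geq0\}\ \cup\ \{(s,w):\re w\geq0\text{ and \eqref{eq:quad} holds}\}.\]
When $\lambda=0$, equation~\eqref{eq:quad} factors, and $z_0$ is a zigzag made of three straight pieces:
\begin{equation}\label{eq:zig}
w=\tfrac{1-i}{2}(1+s)\ \ (s\geq-1),\qquad w=0\ \ (|s|\leq1),\qquad w=\tfrac{1+i}2(1-s)\ \ (s\leq1).
\end{equation}
Now fix a smooth function $\lambda(t)$ that equals $1$ for $t\leq0$, equals $0$ for $t\geq1$, and has $\lambda'<0$ on $(0,1)$. Let
\[ Z=\{(t,s,w):(s,w)\in z_{\lambda(t)}\}\subset\R^2\times\C .\]

\begin{lemma}\label{lem:model}\
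\begin{enumerate}
\item The surface $Z$ satisfies the local conditions of Definition~\ref{def:folded}, with $\R^2$ in place of $S^n$. Its negative part is $\{c\geq0,\ w=0\}$, and it has one branch point. The curve $z_1$ is a graph over the $s$--axis.
\item Every crease angle of $Z$, and $\arg w$ at every point of $Z$ with $w\neq0$, lies in $[-\pi/4,\pi/4]$.
\item There is a properly embedded plane $V_0\subset\R\times\C$ containing every $z_\lambda$, and $Z$ is a properly embedded plane in $\R\times V_0\cong\R^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $w$ is a purely imaginary root of~\eqref{eq:quad}, then taking imaginary parts gives $w=0$, and so $c=0$. When $c=0$ the roots are $0$ and $1-is$. For $c$ near zero the small root satisfies
\begin{equation}\label{eq:small}
w=\frac{c}{1-is-w},
\end{equation}
so its real part has the sign of $c$. By continuity, both roots lie in the right half-plane when $c>0$, and exactly one does when $c<0$. In particular $z_1$ is a graph, since $c<0$ whenever $\lambda=1$.

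The set $E=\{c\geq0\}\subset\R^2$ is $\{1-s^2\geq2\lambda(t)\}$, a half-strip with a rounded end. We have $dc\neq0$ on $\pd E$, and by~\eqref{eq:small} the small root meets $E\times\{0\}$ in a crease. The discriminant of~\eqref{eq:quad} is
\[ s^2-1-2is+4\lambda(t)\chi(s).\]
It vanishes only where $s=0$ and $\lambda(t)=1/4$, a single interior point of $E$, and it is a submersion there. This is the branch point. Everywhere else the roots are simple, so they are locally graphs over $\R^2$.

(2) By~\eqref{eq:small}, the crease angle is $\arg(1+is)$, and $|s|\leq1$ on $\pd E$. Let $w=re^{i\varphi}$ be a root with $r>0$ and $|\varphi|<\pi/2$. Dividing~\eqref{eq:quad} by $w$ gives
\[ (r+c/r)\cos\varphi=1,\qquad (r-c/r)\sin\varphi=-s .\]
If $|\varphi|>\pi/4$, then $4c=(r+c/r)^2-(r-c/r)^2>2-2s^2$, which contradicts the definition of $c$.

(3) Let $V_0$ be the surface on which $w^2-(1-is)w$ is real. Writing $w=u+iv$, its equation is $v=u(2v+s)$, so it is a graph over the coordinates $(u,2v+s)$. It contains every $z_\lambda$, because $c$ is real.

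Both $E$ and the closure $E'$ of its complement are closed half-planes, topologically. The two roots over $E$ form a double cover of $E$ branched at one point, which is a strip $\R\times[0,1]$. One edge of this strip lies in $\{w=0\}$ and is glued to $E\times\{0\}$. The other edge is glued to the single sheet over $E'$. So $Z$ is the union of a strip and two half-planes, and is a plane.
\end{proof}

We will use this model in families. Let $G$ be a compact $(n-1)$--manifold, and let $F\subset\Int G$ be a compact submanifold of codimension zero. Choose a bicollar $\pd F\times\R\subset\Int G$ whose second coordinate $t$ is at most $0$ exactly on $F$. Extend $\lambda(t)$ to a smooth function on $G$, equal to $1$ on $F$ and to $0$ outside $F$ and the bicollar. Define
\[ Z_F=\{(y,s,w)\in G\times\R\times\C:(s,w)\in z_{\lambda(y)}\}.\]
Parts (1) and (2) of Lemma~\ref{lem:model} carry over to $Z_F$, whose branch points form a copy of $\pd F$. Its negative part is obtained from the slab $G\times[-1,1]$ by cutting out the part over $F$ and rounding off what is left.

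\begin{lemma}\label{lem:cut}
There is a constant $C$, independent of $G$ and $F$, such that after rounding $Z_F$ is isotopic to $G\times z_0$ by an isotopy with compact support in $\Int G\times\{|s|<C,\ |w|<C\}$.
\end{lemma}

\begin{proof}
Round the creases of $Z$ inside $\R\times V_0$, so that $Z$ remains a product for large $t$. The curves $z_0$ and $z_1$ are now properly embedded lines in the plane $V_0$ that agree outside a compact set. Hence there is a compactly supported isotopy $g_\tau$ of $V_0$ with $g_1(z_0)=z_1$. Applying $g_{\tau\lambda(y)}$ over each $y\in G$ carries $G\times z_0$ to a submanifold that agrees with $Z_F$ outside the bicollar. Over the bicollar, this submanifold is $\pd F\times Z'$, where
\[ Z'=\{(t,q):q\in g_{\lambda(t)}(z_0)\}\subset\R\times V_0 .\]

The pair $(\R\times V_0,Z')$ is diffeomorphic to $(\R^3,\R^2)$, and the plane $Z$ agrees with $Z'$ outside a compact set. So $Z$ and $Z'$ meet a large 3--ball in disks with the same boundary. By the smooth Schoenflies theorem in dimension three, these disks are isotopic relative to the boundary. (This is the simplest case of the uniqueness of trivial disks, which underlies~\cite{MZ1,MZ2}.) Take the product of this isotopy with $\pd F$. Neither isotopy of the model depends on $G$ or $F$, which gives the constant $C$.
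\end{proof}

\section{Proofs}\label{sec:proofs}

In the first subsection we put an arbitrary submanifold in folded position. In the second, we remove one cell from the negative part. In the third, we remove the whole negative part and deduce Theorem~\ref{main} and its corollaries. The last subsection, which is independent of the others, proves Theorem~\ref{mainPL}.

\subsection{The existence of folded positions}

We use the compression theorem of Rourke and Sanderson~\cite{RS} in the following form. If a closed $n$--manifold in $\R^{n+1}\times\R$ has a nowhere vanishing normal vector field, then it can be isotoped so that its projection to $\R^{n+1}$ is an immersion.

The next lemma plays the role of the Morse normal form in~\cite{MZ2}. It is also an elementary case of the simplification of singularities studied by Eliashberg and Mishachev~\cite{EM}.

\begin{lemma}\label{lem:fold}
Every closed, oriented $n$--dimensional submanifold $M\subset S^{n+2}$ is isotopic to a $\pi/4$--folded submanifold.
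\end{lemma}

\begin{proof}
Isotope $M$ into $\R^n\times\C\subset S^n\times\C$, and let $h=\re w$. The normal bundle of $M$ is an oriented plane bundle with zero Euler class, so it is trivial. By the compression theorem, we may assume that $(p,h):M\to\R^{n+1}$ is an immersion. We may also assume that $h|_M$ is Morse, with distinct critical values $h_1,\dots,h_m$.

Push $M$ in the direction normal to this immersion, keeping $\im w$ constant. For small $\delta$ this gives an embedded hypersurface $V=M\times[-\delta,\delta]$, with second coordinate $t$, on which $(p,h)$ is a local diffeomorphism. Let $\xi$ be the vector field on $V$ with $dp(\xi)=0$ and $dh(\xi)=1$. After scaling $\im w$ by a small constant, we have $|d(\im w)(\xi)|<1$. Fix $K>\max|dt(\xi)|$.

Let $\Gamma\subset V$ be the set where $dh\wedge dt=0$. It consists of the critical points of $h$ on the slices $M\times\{t\}$. At the $j$th critical point of $h|_M$ we have $dh=\mu_j\,dt$ with $\mu_j\neq0$. Choose $\eta>0$ so that the intervals $[h_j-\eta,h_j+\eta]$ are disjoint. If $\delta$ is small, then $\Gamma$ consists of one arc through each critical point, parametrized by $t$. On the $j$th arc, $|h-h_j|<\eta$, and $\mu_jt(h-h_j)>0$ for $t\neq0$.

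Choose a piecewise linear function $\phi:\R\to(-\delta,\delta)$, with all slopes equal to $\pm K$, such that for each $j$
\[ \phi(h_j)=0\qquad\text{and}\qquad \mu_j(h-h_j)\phi(h)<0\ \text{ for }0<|h-h_j|\leq\eta .\]
A sufficiently fine sawtooth will do. Note that $\phi$ is linear near $h_j$, with $\mu_j\phi'(h_j)<0$. For $\tau\in[0,1]$, let
\[ M_\tau=\{t=\tau\phi(h)\}\subset V .\]
By the sign conditions, $M_\tau$ meets $\Gamma$ only at the critical points of $h|_M$. At the $j$th of these,
\[ d\bigl(t-\tau\phi(h)\bigr)=\bigl(1-\tau\mu_j\phi'(h_j)\bigr)\,dt\neq0 .\]
At all other points of $M_\tau$, the forms $dh$ and $dt$ are independent. These statements remain true if the corners of $\phi$ are smoothed slightly. So the family $M_\tau$ gives an isotopy from $M=M_0$ to the rounding of $M_1$.

The hypersurface $M_1$ is smooth except over the corners of $\phi$, where two pieces meet without being tangent. The derivative of $t-\phi(h)$ along $\xi$ is $dt(\xi)-\phi'(h)$. This is nonzero, and its sign is opposite to that of $\phi'$. Hence $p$ is an immersion on each smooth piece, and adjacent pieces have opposite signs. Thus $M_1$ is folded.

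Near the crease, the two points of $M_1$ over a point of $S^n$ lie on one flow line of $\xi$. So on the crease, $\psi$ is a real multiple of $dw(\xi)=1+i\,d(\im w)(\xi)$. Every crease angle is therefore within less than $\pi/4$ of $0$ or of $-\pi$, and lies in $(-5\pi/4,\pi/4)$.
\end{proof}

\subsection{Deleting a cell}

\begin{proposition}\label{prop:delete}
Let $M=P\cup N$ be $\theta$--folded, let $U\subset N$ be flat, and let $H\subset U$ be a cell at every point of which $\theta$ is clear. Then $M$ is isotopic to a folded submanifold $M'=P'\cup N'$ such that
\begin{enumerate}
\item $N'\subset N$, and $N'$ approximates $N\ominus H$ as closely as desired;
\item every point of $M'\setminus M$ has $w\neq0$ and $\arg w\in(-5\pi/4,\theta]$; and
\item every crease angle of $M'$ lies in $(-5\pi/4,\theta]$.
\end{enumerate}
In particular, if $\theta<\theta'<3\pi/4$, then $M'$ is $\theta'$--folded, and $\theta'$ is clear for $M'$ wherever it is clear for $M$.
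\end{proposition}

\begin{proof}
Obtain $G$ from $H\cap\pd N$ by removing a thin collar of its boundary, and obtain $F$ from $G$ in the same way. Round the corners of $H$ to get a smooth ball $D_0\subset H$ whose boundary contains a neighborhood of $G$ in $\pd N$. Choose a bicollar of $\pd D_0$ in $S^n$, with coordinate $\sigma$ positive inside $D_0$. If $G$ is empty, only Step~2 below is needed.

\smallskip
\emph{Step 1: straighten $P$ near $G$.}
In a small neighborhood of $G\times\{0\}$ in $S^n\times\C$, the set $M$ consists of the flat sheet $N$ and a graph $w=\sigma e^{\ell(x)}$ over $\{\sigma\geq0\}$. Here $\ell$ is complex-valued, with $\im\ell\in(-5\pi/4,\theta)$. The imaginary part of the constant
\[ \ell_0=-\tfrac12\log2+i(\theta-\pi/2)\]
lies in the same interval. Interpolate linearly from $\ell$ to $\ell_0$, using a cutoff function that equals $1$ near $G$ and has very small support. This is an isotopy through $\theta$--folded submanifolds. It fixes $N$, and the points that move keep $\arg w$ in $(-5\pi/4,\theta)$. In particular, $\theta$ stays clear on $H$. We may therefore assume that, over $G\times[0,\sigma_0]$ for some $\sigma_0>0$, the sheet of $P$ adjacent to $N$ is
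\[ w=2^{-1/2}\,\sigma\, e^{i(\theta-\pi/2)} .\]

\smallskip
\emph{Step 2: push a disk across its bridge ball.}
By Lemma~\ref{lem:open}, the direction $\theta$ is clear on an open neighborhood $D^+$ of $H$ in $S^n$. Let $C$ be the constant of Lemma~\ref{lem:cut}, and take $\eps>0$ very small. Let $D\subset\Int N$ be the ball obtained from $D_0$ by removing the collar $\{0\leq\sigma<2\eps\}$. Fix $R>\max_M|w|$, and choose a smooth function $r:S^n\setminus\Int D\to[0,\infty)$ such that
\begin{itemize}
\item $r$ vanishes exactly on $\pd D$, and $dr\neq0$ there;
\item $r=2^{-1/2}(2\eps-\sigma)$ on $G\times[-C\eps,2\eps]$; and
\item $r=R$ outside $D^+$.
\end{itemize}
Let $Q$ be the graph $w=r(x)e^{i\theta}$ over $S^n\setminus\Int D$. Extend $r$ by zero over $D$, and let $B\subset\Pi_\theta$ be the closure of
\[ \{(x,\rho e^{i\theta}):x\in S^n,\ \rho\geq r(x)\}.\]
This is a standard half-ball, bounded by the disks $D$ and $Q$. We have $B\cap M=D$: over $D^+$ this holds because $\theta$ is clear, and elsewhere it holds by the choice of $R$. Thus $B$ is a bridge ball for $D$, and pushing $D$ across $B$ is an isotopy from $M$ to
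\[ M_1=(M\setminus\Int D)\cup Q .\]
Near $\pd D$, both $Q$ and $N\setminus\Int D$ lie over the outside of $D$, so $Q$ is positive. Hence $M_1$ is folded, with negative part $N\setminus\Int D$. The new crease $\pd D$ has angle $\theta$, and the new points have $\arg w=\theta$.

\smallskip
\emph{Step 3: cut the slab between $D$ and $\pd N$.}
Over the bicollar of $G$, introduce the coordinates
\[ s=\sigma/\eps-1,\qquad W=\eps^{-1}e^{-i(\theta-\pi/4)}\,w .\]
For small $\eps$, the only parts of $M_1$ that meet the box $G\times\{|s|<C,\ |W|<C\}$ are the straightened sheet of $P$, the slab $G\times[0,2\eps]\subset N$, and $Q$. In the new coordinates, these are the three pieces of~\eqref{eq:zig}. So $M_1$ agrees with $G\times z_0$ in the box. Replace this by $Z_F$, and call the result $M'$. By Lemma~\ref{lem:cut}, $M'$ is isotopic to $M_1$.

By Lemma~\ref{lem:model}(1), $M'$ is folded. The new graphs are positive, because in each copy of $Z$ they form a connected set that contains unchanged points of $P$. The branch points have the form required by Definition~\ref{def:braid}, because $W$ is a complex multiple of $w$. By Lemma~\ref{lem:model}(2), the new points and the new crease angles have argument in $[\theta-\pi/2,\theta]$. Together with Steps 1 and 2, this proves (2) and (3).

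Finally, $N'$ is obtained from $N$ by removing $\Int D$, cutting out the slab $F\times[0,2\eps]$ that joins $D$ to $\pd N$, and rounding off the rest of the slab. It differs from $N\ominus H$ by a collar, which is as thin as we like if $\eps$, the rounding of $H$, and the collars used to define $G$ and $F$ are small. This proves (1).
\end{proof}

\subsection{The existence of closed braids}

Deleting a cell creates new sheets, which might block the rays needed for the remaining cells. The last sentence of Proposition~\ref{prop:delete} shows that this does not happen within one flat set, provided that the directions are used in increasing order.

\begin{proposition}\label{prop:chart}
Let $M=P\cup N$ be $\theta_0$--folded, and let $\theta_0<\theta_1<3\pi/4$. Let $K\subset U\subset N$, where $K$ is compact, $U$ is open in $N$, and $p$ is injective on the closure of $U$. Then $M$ is isotopic to a $\theta_1$--folded submanifold whose negative part is contained in $N\setminus K$.
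\end{proposition}

\begin{proof}
After a translation, which we undo at the end, we may assume that $U$ is flat. At each $x\in K$, some direction in $(\theta_0,\theta_1)$ is clear. By Lemma~\ref{lem:open} and compactness, there are open sets $O_1,\dots,O_m\subset U$ covering $K$, and open intervals $I_1,\dots,I_m\subset(\theta_0,\theta_1)$, such that every direction in $I_j$ is clear at every point of $O_j$. Shrink the intervals until they are pairwise disjoint, and number them so that $I_1<\dots<I_m$. Choose compact sets $K_j\subset O_j$ that cover $K$.

For $j=1,\dots,m$ in turn, apply Lemma~\ref{lem:carve} to the parts of $K_j$ and $O_j$ in the current negative part. This gives a finite sequence of cells in $O_j$. Choose an increasing sequence of directions in $I_j$, one for each cell, and delete the cells one at a time by Proposition~\ref{prop:delete}.

Each direction $\theta$ that we use is larger than $\theta_0$ and than all the directions used before it. So when its turn comes, the submanifold is $\theta$--folded and $\theta$ is still clear on $O_j$, as Proposition~\ref{prop:delete} requires. At the end the negative part misses every $K_j$, and the submanifold is $\theta_1$--folded.
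\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{lem:fold}, we may assume that $M=P\cup N$ is $\pi/4$--folded. Since $p|_N$ is an immersion, $N$ is covered by compact sets $K_1,\dots,K_m$, where $K_j$ lies in an open set $U_j\subset N$ on whose closure $p$ is injective. Choose
\[ \pi/4=\theta_0<\theta_1<\dots<\theta_m<3\pi/4 .\]
Suppose that $M$ has been isotoped to be $\theta_{j-1}$--folded, with negative part $N_{j-1}\subset N\setminus(K_1\cup\dots\cup K_{j-1})$. Apply Proposition~\ref{prop:chart} to $K_j\cap N_{j-1}\subset U_j\cap N_{j-1}$. The result is $\theta_j$--folded, and its negative part is contained in $N_{j-1}\setminus K_j$.

After $m$ steps the negative part is empty. There is then no crease, and every point is positive or a branch point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor3}]
Let $M$ be a simple closed braid with $n=3$. Its branch points form a closed 1--manifold $L$, and $p|_L$ is an immersion. Over a small ball in $S^3$, the braid is a union of pieces at positive distance from each other. We may move any one piece by $(x,w)\mapsto(g(x),w)$, where $g$ is a diffeomorphism close to the identity with compact support in the ball. The result is an isotopic simple closed braid. These moves realize all small local perturbations of $p|_L$, so by general position we can make $p|_L$ an embedding.
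\end{proof}

\begin{proof}[Proof of Corollary~\ref{corpoly}]
By Theorem~\ref{main} and Lemma~\ref{lem:poly}, the submanifold is isotopic to the zero set of a monic polynomial satisfying $(*)$. The zero set is compact, so $(*)$ is a $C^1$--open condition on the coefficients, and it implies that $0$ is a regular value. Approximate the coefficients in $C^1$ by polynomials. Linear interpolation gives an isotopy of the zero sets.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor4}]
By a theorem of Cappell and Shaneson~\cite{CS}, such a manifold embeds smoothly in $\R^6$ if and only if it is spin and has signature zero. Now apply Theorem~\ref{main}.
\end{proof}

\subsection{The piecewise linear case}\label{subsec:PL}

Write $\R^{n+k}=\R^{n+1}\times\R^{k-1}$. Let $\pi$ be the projection to the first factor, and let $A=\pi^{-1}(0)$ be the axis. A \emph{fiber} is the preimage under $\pi$ of an open ray from the origin. An oriented simplex $(v_0,\dots,v_n)$ is \emph{positive} or \emph{negative} according to the sign of $\det(\pi v_0,\dots,\pi v_n)$. If this determinant is nonzero, the simplex misses $A$ and meets each fiber at most once. As in~\cite{Ka2,Ko}, a closed, oriented PL $n$--manifold is a \emph{closed braid} if it is a union of positive simplices. The map $\pi/|\pi|$ then restricts to a branched covering of $S^n$.

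We use two standard facts. First, a linear embedding of a finite simplicial complex remains an embedding when its vertices are moved slightly, and the move is realized by an ambient isotopy. Second, if an $(n+1)$--simplex $q*\sigma$ meets $M$ exactly in its face $\sigma$, then replacing $\sigma$ by $q*\pd\sigma$ changes $M$ by an ambient isotopy.

\begin{proof}[Proof of Theorem~\ref{mainPL}]
After a small perturbation, $M$ is a union of $d$ simplices with disjoint interiors, each of them positive or negative. It suffices to replace one negative simplex $\tau$ by a union of positive simplices while leaving the others unchanged.

For $q\in A$, let $Y_q$ be the set of $x\in\tau$ for which the segment $(x,q]$ meets $M$. The segments from $x$ to distinct points of $A$ meet only at $x$, and their interiors lie in the fiber through $x$. This fiber contains at most $d$ points of $M$. So each $x\in\tau$ belongs to at most $d$ of the sets $Y_q$.

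Since $k\geq2$, we can choose a finite set $S\subset A$ with more than $2^{n+1}d$ elements. The set $Y_q$ is the image of $\bigl((q*\tau)\cap M\bigr)\setminus\tau$ under central projection from $q$, so it is a finite union of relative interiors of convex polytopes. Triangulate $M$ so that $\tau$ is a subcomplex and each $Y_q$ with $q\in S$ is a union of open simplices. An $n$--simplex $\sigma\subset\tau$ of this triangulation has fewer than $2^{n+1}$ open faces, each contained in at most $d$ of these sets. Hence $\sigma$ misses $Y_{q_\sigma}$ for some $q_\sigma\in S$. In other words,
\[ (q_\sigma*\sigma)\cap M=\sigma ,\]
and the cone $q_\sigma*\sigma$ is a bridge ball for $\sigma$.

By the first standard fact, we may move the points $q_\sigma$ slightly along $A$ so that they are distinct. Each fiber contains at most one point of $\tau$. It follows that the cones on two simplices $\sigma$ and $\sigma'$ meet only in $\sigma\cap\sigma'$. So the union of $M$ and all the cones is a linearly embedded complex. It remains embedded when, for each $\sigma=(v_0,\dots,v_n)$, we move $q_\sigma$ to a nearby point $q_\sigma'$ with
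\[ \pi q_\sigma'=-\eps\,(\pi v_0+\dots+\pi v_n),\qquad \eps>0 \text{ small}.\]

Now replace each $\sigma$ by $q'_\sigma*\pd\sigma$. This is an ambient isotopy, by the second standard fact. The new oriented simplices are obtained from $(v_0,\dots,v_n)$ by substituting $q'_\sigma$ for one vertex. Each has determinant $-\eps\det(\pi v_0,\dots,\pi v_n)>0$, and so is positive.
\end{proof}

\section{Uniqueness of closed braids}\label{sec:unique}

Markov's theorem says that two closed braids representing the same link are related by braid isotopy and stabilization, and Kamada gave a version for surfaces in $\R^4$~\cite{Ka2}. We do not prove such a theorem in higher dimensions, but Lemma~\ref{lem:poly} suggests a statement.

Call the zero set of a monic polynomial with smooth coefficients a \emph{polynomial braid} if $0$ is a regular value. Roots of any multiplicity are allowed. Given a polynomial braid with $n\geq2$, add a distant sheet $S^n\times\{Re^{i\theta}\}$. Over a small ball, pull this sheet along a clear ray toward a sheet of the braid, until in local coordinates the two sheets are the roots of
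\[ u^2=x_1+i\,(x_2^2+\dots+x_n^2-\tau)\]
with $\tau<0$. Then let $\tau$ become positive. This creates a sphere of branch points and takes the connected sum of the braid with an unknot, so it raises the degree by one and preserves the isotopy class. We call this operation a \emph{stabilization}.

\begin{conjecture}
For $n\geq2$, any two isotopic simple closed braids in $S^{n+2}$ are related by stabilizations, their inverses, and isotopies through polynomial braids.
\end{conjecture}

Our construction depends on a folded position, a sequence of cells, and a direction for each cell. A proof of the conjecture along the same lines would have to show that changing these choices alters the braid only by the moves above.

\end{document}
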